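\documentclass[11pt]{article}
\usepackage{cite}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cl}{\operatorname{cl}}

\title{Tight eigenvalue and expansion conditions for Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu_2$ and $\mu_n$ be the second smallest and the largest Laplacian eigenvalue of a non-empty graph $G$ on $n$ vertices. Brouwer and Haemers showed that $2\mu_2\ge\mu_n$ forces a perfect matching when $n$ is even, and Gu and Liu showed that it makes $G$ factor-critical when $n$ is odd. We prove that for large $n$ the same condition forces a Hamilton cycle. No assumption on the degrees is needed, and the constant $2$ is best possible. The proof rests on a combinatorial criterion, which also shows that for every $C>2$ all large $C$-expanders are Hamiltonian. This is false for $C=2$, and was known for sufficiently large $C$. The key lemma says that P\'osa's rotation inequality remains valid when the rotations are confined to a random half of the graph.
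\end{abstract}

\section{Introduction}
Let $G$ be a finite simple graph with $n$ vertices and at least one edge. For $X\subseteq V(G)$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$, and let $N[X]=X\cup N(X)$. A {\bf Hamilton cycle} is a cycle through all vertices, and a {\bf linear forest} is a disjoint union of paths. The {\bf Laplacian matrix} of $G$ is its diagonal degree matrix minus its adjacency matrix. We write $0=\mu_1\le\mu_2\le\dots\le\mu_n$ for its eigenvalues.

The ratio $\mu_2/\mu_n$ controls spanning subgraphs even when $G$ is irregular. Gu and Liu~\cite{GuLi} used it to give a tight lower bound on the matching number, as well as conditions for even factors and for spanning trees of maximum degree $k\ge3$. For matchings the critical ratio is $1/2$.

\begin{theorem}[Brouwer and Haemers~\cite{BrHa}, Gu and Liu~\cite{GuLi}]\label{old}
Suppose that $2\mu_2\ge\mu_n$. For even $n$, the graph $G$ has a perfect matching. For odd $n$, so does $G-v$ for every vertex $v$.
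\end{theorem}

Hamilton cycles have proved much harder. Krivelevich and Sudakov~\cite{KrSu} and Butler and Chung~\cite{BuCh} obtained them when $\mu_2/\mu_n$ tends to $1$ fast enough, and Gu~\cite[Conjecture 5.11]{GuHa} conjectured that some constant ratio below $1$ is sufficient. Call $G$ a {\bf $C$-expander} if $|N(X)|\ge C|X|$ whenever $|X|<n/(2C)$, and any two disjoint sets of at least $n/(2C)$ vertices are joined by an edge. After earlier work of Hefetz, Krivelevich and Szab\'o~\cite{HKS}, the following was proved.

\begin{theorem}[Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}]\label{dm}
If $C$ is sufficiently large, then every $C$-expander with $n\ge 3$ is Hamiltonian.
\end{theorem}

Ma, Tang, Wang and Zheng~\cite{MTWZ} deduced Gu's conjecture from Theorem~\ref{dm}, with an unspecified constant close to $1$. For regular graphs whose degree is at least a power of $\log n$, much weaker spectral conditions suffice; see \cite{BrJa,Mu}. Sharp spectral bounds on toughness are also known~\cite{GuHa,GrZh}. However, toughness cannot decide what happens at the ratio $1/2$, since $K_{s,s}$ has this ratio for $s\ge2$ and is less tough than the Petersen graph.

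In this paper, we show that for large graphs the hypothesis of Theorem~\ref{old} already gives a Hamilton cycle.

\begin{theorem}\label{spec}
There is $n_0$ such that every graph with $n\ge n_0$ and $2\mu_2\ge\mu_n$ is Hamiltonian.
\end{theorem}

The condition is tight, because $K_{s,s+1}$ is not Hamiltonian and has $\mu_2/\mu_n=s/(2s+1)$. A Hamilton cycle yields both conclusions of Theorem~\ref{old}. We do not know whether one can take $n_0=3$. For regular graphs we obtain the following.

\begin{corollary}
A $d$-regular graph with $n\ge n_0$ is Hamiltonian if all its adjacency eigenvalues except the largest have absolute value at most $d/3$. In particular, all but finitely many non-bipartite Ramanujan graphs of degree at least $35$ are Hamiltonian.
\end{corollary}

Our second result gives the optimal constant in Theorem~\ref{dm} for large graphs. It also shows that P\'osa's expansion condition~\cite{Po}, the usual first step towards Hamiltonicity of random graphs, is sufficient by itself as soon as its constant exceeds $2$.

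\begin{theorem}\label{expa}
Let $C>2$, and let $n$ be sufficiently large in terms of $C$. If $G$ is a $C$-expander, or if $|N(X)|\ge C|X|$ for all $X$ with $|X|\le n/4$, then $G$ is Hamiltonian.
\end{theorem}

The graphs $K_{2s,2s+1}$ satisfy both hypotheses with $C=2$, so this result is sharp as well.

Both theorems come from one criterion. Call a non-empty set $X$ {\bf $\eps$-poor} if it contains an independent set $I$, possibly empty, with $|N[X]\setminus I|\le(2+\eps)|X|$. Such a set has $|N(X)|\le(2+\eps)|X|$.

\begin{theorem}\label{crit}
For $0<\eps\le1/10$ there are $\gamma_0>0$ and $n_1$ with the following property. Let $G$ have $n\ge n_1$ vertices, and let $M$ be a set of at most $\gamma_0n$ disjoint pairs of vertices, regarded as new edges. Suppose that either $A=B=V(G)$, or $G$ is bipartite with classes $A,B$ and
\begin{equation}\label{bal}
2|A|-|A\cap V(M)|=2|B|-|B\cap V(M)|.
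\end{equation}
Suppose also that in $G$
\\$(i)$ $|N[X]\setminus V(M)|\ge(3+\eps)|X|$ whenever $|X|\le\eps n$, and
\\$(ii)$ any two disjoint $\eps$-poor sets $X\subseteq A$ and $Y\subseteq B$ are joined by an edge.
\\Then $G+M$ has a Hamilton cycle containing $M$.
\end{theorem}

The outline of the proof follows~\cite{DMMPS}. One sets aside an absorbing subgraph, and merges the paths of a linear forest by rotating in two disjoint groups of paths. Splitting into two groups appears to lose a constant factor of expansion. Our main observation is that a random split loses nothing. A neighbor on an untouched path is usable only with probability $1/2$, but it then produces two new ends instead of one.

We prove this rotation lemma in the next section. Section~\ref{sabs} constructs the absorbing subgraph, Section~\ref{sproof} proves Theorems~\ref{crit} and~\ref{expa}, and Section~\ref{sspec} proves Theorem~\ref{spec}.

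\section{A rotation lemma}
Until the proof of Theorem~\ref{crit} is complete, $G,M,A,B,\eps$ are as in that theorem, $V=V(G)$, and poor means $\eps$-poor. We take $\gamma_0$ small and $n$ large in terms of $\eps$. Implied constants depend only on $\eps$.

Let $F$ be a graph of maximum degree at most two with $V(F)\subseteq V$. We call its components {\bf cells}, and its vertices of degree at most one {\bf holes}. A {\bf sequence} starts at a hole, which is its first {\bf end}, and consists of zero or more rotations. If $x$ is the current end, a {\bf rotation} with {\bf pivot} $z\in V(F)$ adds an absent edge $xz$ of $G$ and deletes a present edge $zy$, without creating a cycle. The new end is $y$. The path containing the current end is {\bf active}.

If $z$ is on the active path and $xz$ is absent, there is exactly one such rotation. If $z$ has degree two and is not on the active path, there are two. A sequence {\bf touches} the cells that contain its start or a pivot, and it {\bf alters} the endpoints of the edges it adds or deletes. Its net effect on degrees is to add one at the start and subtract one at the last end.

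Suppose that two sequences touch disjoint sets of cells and that their last ends $x,y$ are adjacent in $G$. We {\bf merge} them by performing both and adding $xy$. This creates no cycle, raises the degrees of the two starts by one, and preserves all other degrees.

A {\bf system} consists of the following data.
\begin{itemize}
\item A set $P\subseteq V(F)$, and a division of the cells into {\bf free} and {\bf reserved} ones, where every free cell has at most $2n^{0.3}$ vertices.
\item Some sequences called {\bf seeds}. Each has a {\bf support}, a set of cells that includes those it touches. Unless we say otherwise, it includes no others.
\item A family of {\bf members}, including all seeds. A member is a seed followed by further rotations, whose number is its {\bf depth}. Undoing the last rotation of a member of positive depth gives a member.
\end{itemize}
We require the following.
\begin{itemize}
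\item[(R)] Let $\sigma$ be a member of depth at most $\log^2n$ ending at $x$. If $z\in P$ is not altered by $\sigma$ and $xz\in E(G)\setminus E(F)$, then some rotation with pivot $z$ extends $\sigma$ to a member. If in addition $z$ lies in a free cell that $\sigma$ does not touch, then two such rotations do.
\end{itemize}
Given a set $\cA$ of free cells, a member is {\bf available} if $\cA$ contains every free cell that it touches or that lies in the support of its seed. Let $R_t=R_t(\cA)$ be the set of last ends of available members of depth at most $t$. Let $E$ be the set of vertices of $P$ that are altered by an available seed without being the last end of that seed.

\begin{lemma}\label{rot}
Let $\cA$ be a uniformly random set of free cells. With probability $1-O(n^{-0.1})$, for every $t\le\log^2n$ there is an independent set $I\subseteq R_t$ such that
\begin{equation}\label{posa}
|(N[R_t]\setminus I)\cap P|\le 2|R_{t+1}|+|E|+n^{0.9}.
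\end{equation}
If there are no free cells, this holds without the term $n^{0.9}$.
\end{lemma}
\begin{proof}
Fix $t$. Let $K=K(\cA)$ consist of the vertices $z\in P$ that have an $F$-neighbor in $R_t$, or are adjacent to the end of an available member of depth at most $t$ which does not alter $z$. Both $K$ and $R_{t+1}$ increase with $\cA$.

Suppose that $z\in P\setminus(K\cup E)$ is adjacent to the end of an available member $\sigma$ of depth at most $t$. Then $\sigma$ alters $z$. If its seed does so, the seed ends at $z$. Otherwise, $z$ is not the pivot of the first rotation that alters it, since that would put an $F$-neighbor of $z$ in $R_t$. In both cases $z$ is the end of an available member of smaller depth than $\sigma$. Hence $N(R_t)\cap P\subseteq K\cup E$. Also $I=(R_t\cap P)\setminus(K\cup E)$ is independent, because each of two adjacent vertices of $I$ would be reached at a smaller depth than the other. So the left side of (\ref{posa}) is at most $|K|+|E|$.

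Let $d(z)$ be the number of $F$-neighbors of $z$ in $R_{t+1}$, so that $\sum_zd(z)\le2|R_{t+1}|$. If $z\in K$ and its cell is reserved or in $\cA$, then $d(z)\ge1$ by (R). If $z$ lies in a cell $Q\in\cA$ and $z\in K(\cA\setminus\{Q\})$, then $z$ is adjacent to the end of an available member that does not touch $Q$, and (R) gives $d(z)=2$. For a free cell $Q$, put $g_Q=|K(\cA\setminus\{Q\})\cap Q|$, and let $\xi_Q$ be $-1$ if $Q\in\cA$ and $1$ otherwise. Summing over the cells, we get
\[
|K|\le2|R_{t+1}|+\Delta,\qquad\text{where }\ \Delta=\sum_{Q\text{ free}}\xi_Qg_Q.
\]
This proves the last assertion.

Say that $Q$ is pivotal for a function of $\cA$ if changing $\xi_Q$ changes its value. For a monotone $0/1$-valued function $\psi$, the Cauchy--Schwarz inequality gives the standard influence bound
\[
\frac12\sum_Q|Q|\Pr(Q\text{ is pivotal for }\psi)=\Big|\mathbb E\Big[\psi\sum_Q|Q|\xi_Q\Big]\Big|\le\Big(\sum_Q|Q|^2\Big)^{1/2}\le2n^{0.65}.
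\]
Let $\lambda=n^{0.9}$, and let $\phi_a$ be the indicator of the event that $|R_{t+1}|\le a$ and $|K|\ge2a+\lambda/2$. It is a product of two monotone indicators. Since $g_Q\le |Q|$ and $g_Q$ does not depend on $\xi_Q$,
\[
\frac\lambda2\,\mathbb E\phi_a\le\mathbb E[\Delta\phi_a]\le\frac12\sum_Q|Q|\Pr(Q\text{ is pivotal for }\phi_a)\le4n^{0.65}.
\]
If $|K|>2|R_{t+1}|+\lambda$, then $\phi_a=1$ for one of $O(n^{0.1})$ multiples $a$ of $\lambda/4$. This has probability $O(n^{-0.15})$, and a union bound over $t$ finishes the proof.
\end{proof}

We call $\cA$ {\bf typical} if the conclusion of Lemma~\ref{rot} holds. We will apply the lemma with sets $Z\subseteq W\subseteq V$ such that
\begin{equation}\label{zw}
|W|\le\eps^2n/4,\qquad |N[X]\setminus W|\ge(3+\eps/2)|X|\ \text{ for all }X\subseteq V\setminus Z\text{ with }|X|\le\eps n/2.
\end{equation}

\begin{lemma}\label{grow}
Assume (\ref{zw}), and consider a system whose members end outside $Z$. Let $\cA$ be typical, let $t_0\le\frac12\log^2n$, and suppose that $|R_{t_0}|\ge s\ge n^{0.91}$. Put $t_1=t_0+\lceil10\eps^{-1}\log(2n/s)\rceil$. If
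\[
|E|+|N[R_t]\setminus(P\cup W)|\le\eps s/5\qquad(t_0\le t\le t_1),
\]
then one of $R_{t_0},\dots,R_{t_1}$ is poor.
\end{lemma}
\begin{proof}
If $R_t$ is not poor, then $|N[R_t]\setminus(I\cup W)|\ge(2+\eps/2)|R_t|$ for every independent $I\subseteq R_t$. This follows from the second part of (\ref{zw}) when $|R_t|\le\eps n/2$, and from the first part otherwise. Now (\ref{posa}) gives $|R_{t+1}|\ge(1+\eps/8)|R_t|$. If this held throughout the range, we would have $|R_{t_1}|>n$.
\end{proof}

\section{An absorbing subgraph}\label{sabs}
The graph $G$ may have many vertices of degree three, so even one badly chosen path can leave a vertex that cannot be covered. We therefore build the absorbing subgraph together with a forest that covers its surroundings. The method adapts the tree embedding argument of Friedman and Pippenger~\cite{FrPi}, with the removal of unused parts as in~\cite{DKN}. The use of expansion to find branching forests also appears in~\cite{BeSc}.

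Put $\kappa=3+\eps/2$, $\eta=10^{-5}\eps^4$, $\delta=\eta/200$ and $\ell=\lceil3/\delta\rceil$, and assume $\gamma_0\le\delta$.

\begin{lemma}\label{conn}
After deleting at most $\delta n$ vertices from $G$, any two sets of at least $\eta n/2$ remaining vertices are joined by a path with at most $\ell$ vertices.
\end{lemma}
\begin{proof}
It is enough to show that $|N(X)|\ge2\delta n$ whenever $\eta n/2\le|X|\le n/2$. Indeed, the balls around the two sets then gain $\delta n$ vertices per step until they exceed $n/2$.

Suppose that $|N(X)|<2\delta n$, and let $Y=V\setminus N[X]$. If $A=B=V$, then $X$ and $Y$ are poor, contrary to $(ii)$. In the bipartite case $|A|$ and $|B|$ differ by at most $\delta n$, and we may assume $|X\cap A|\ge|X\cap B|$. Then $|Y\cap A|\le|Y\cap B|+3\delta n$. So $X\cap A$ and $Y\cap B$ are poor, again contrary to $(ii)$.
\end{proof}

Call $U\subseteq V$ {\bf small} if $V(M)\subseteq U$ and $|U|\le\eps^2n/10$. Consider the submodular function $f_U(X)=|N[X]\setminus U|-\kappa|X|$ on sets of size at most $\eps n$. By $(i)$, every minimizer has size at most $2|U|/\eps$. Hence a union of minimizers is a minimizer. Let $\cl(U)$ be the largest one, and put $\widehat U=U\cup N[\cl(U)]$. Then
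\begin{equation}\label{clo}
|\widehat U|\le8|U|/\eps,\qquad |N[X]\setminus\widehat U|\ge\kappa|X|\ \text{ for all }X\subseteq V\setminus\cl(U)\text{ with }|X|\le\eps n/2.
\end{equation}
The operator $\cl$ is monotone. Indeed, if $U\subseteq U'$, $X=\cl(U)$ and $X'=\cl(U')$, then $f_{U'}(X\cup X')-f_{U'}(X')\le f_U(X)-f_U(X\cap X')\le0$.

A {\bf forest over $U$} is an orientation of a forest in $G[\widehat U]$ in which all out-degrees are $0$ or $3$, and every vertex of $\cl(U)$ has out-degree $3$. Vertices of out-degree $3$ are {\bf grown}. To grow any other vertex of $G$ means to give it three outgoing arcs. Distances in oriented forests ignore the orientation.

\begin{lemma}\label{online}
Given a forest over a small set $U$, we can grow up to $\eps^2n/30$ further vertices, chosen adaptively one at a time, so that the new arcs have their heads outside $\widehat U$ and form a forest in the contraction $G/\widehat U$.
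\end{lemma}
\begin{proof}
Let $r$ be the rank function of the cycle matroid of $G/\widehat U$. Let $X$ range over sets of at most $\eps n/2$ initially ungrown vertices, and let $E_X$ be the set of edges $xv$ with $x\in X$ and $v\notin\widehat U$. If $J$ is the current set of new arcs and $d_J^+$ denotes out-degree in $J$, put
\[
h(X)=r(J\cup E_X)-|J|-\sum_{x\in X}\big(3-d_J^+(x)\big).
\]
We keep $h\ge0$; for $X=\emptyset$ this says that $J$ is a forest. The function $h$ is submodular. It is additive when $X$ is split according to the components of $J\cup E_X$ in $G/\widehat U$. If $X\ne\emptyset$ lies in one component, then (\ref{clo}) gives
\begin{equation}\label{rank}
r(J\cup E_X)\ge\lceil\kappa|X|\rceil-1\ge3|X|.
\end{equation}
Thus $h\ge0$ when $J=\emptyset$.

Let $y$ be a vertex that needs another arc. Giving it an edge $e\in E_{\{y\}}$ preserves $h\ge0$ unless $e$ is spanned by $J\cup E_X$ for some $X\not\ni y$ with $h(X)=0$. By additivity, we may take such an $X$ to lie in the component of $y$. By (\ref{rank}), any set with these properties has size at most $2(|J|+1)/\eps\le\eps n/4$. Hence, by submodularity, these sets are closed under unions. If every $e$ failed, the union $X$ would have $h(X)=0$, and $J\cup E_X$ would span $E_{\{y\}}$. Then $h(X\cup\{y\})<0$, a contradiction.
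\end{proof}

A {\bf round} is the following use of Lemma~\ref{online}. Grow some vertices, choose a small set $U'$ containing $\widehat U$ and the endpoints of the new arcs, and grow the remaining vertices of $\cl(U')$. The result is a forest over $U'$. A round is {\bf full} if it begins by growing the ungrown vertices of $\widehat U$ and takes $U'$ minimal. In that case $|\widehat{U'}|\le32|\widehat U|/\eps$. We note two facts.
\begin{itemize}
\item After any number of rounds, each component of the added arcs has at most one vertex in the original set $\widehat U$.
\item Suppose that $j$ full rounds produce the sets $\widehat U=W_0\subseteq\dots\subseteq W_j$. Every present or future arc that meets $W_i$, where $i<j$, lies inside $W_{i+1}$. So vertices outside $W_j$ remain at distance more than $j$ from $W_0$ in the forest.
\end{itemize}

Let $M\subseteq H\subseteq G+M$ with $V(H)$ small, and let some leaves of $H$ be designated as {\bf buds}. We call $H$ {\bf sound} if there are a forest $\cF$ over $V(H)$ and, for each bud $b$, a tree $T_b\subseteq\cF$ directed away from $b$, with the following properties.
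\begin{itemize}
\item The trees are disjoint and meet $H$ only in their roots. Every grown vertex of $T_b$ has exactly two children in $T_b$.
\item The graph $S=H\cup\bigcup_bT_b$ is {\bf convex}, that is, it contains every path of $\cF$ of length at most $4$ whose ends are in $S$.
\end{itemize}
It is enough to find these objects with a forest over a small superset of $V(H)$. We can then delete the arcs whose tails are outside $\cl(V(H))$ and prune the trees, which preserves convexity. In particular, we may assume that the grown vertices are exactly those of $\cl(V(H))$. By $(i)$ we have $\cl(V(M))=\emptyset$, so $M$ is sound with all its vertices as buds.

\begin{lemma}\label{ops}
There is $\gamma_1=\gamma_1(\eps)>0$ such that each of the following operations, applied to a sound graph $H$ with at most $\gamma_1n$ vertices, can be carried out so as to give a sound graph.
\\$(a)$ Pass to a subgraph $H'\supseteq M$ which contains every path of $H$ of length at most $4$ with ends in $H'$. Old buds that are leaves of $H'$ may be kept as buds.
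\\$(b)$ Add as a new component a copy of a given tree with at most $\gamma_1n$ vertices, maximum degree at most $4$, and a vertex of degree $3$. Its leaves become buds.
\\$(c)$ Join two given buds by a new path of length $O(\log n)$, and attach a new bud to every vertex of this path, including its ends.
\\In $(b)$ and $(c)$ all other buds are kept.
\end{lemma}
\begin{proof}
Part $(a)$ follows from the remark above. For the other parts, let $\cF$ and $S$ witness soundness, and let $W_0=\widehat{V(H)}$. Put $k=\ell+3$, $\rho=2k+7$ and $j=(k+1)\rho$. Perform $j$ full rounds. For small $\gamma_1$ we have $|W_j|\le\delta n$. Let $\cN$ denote the forest of all arcs added to $\cF$, now or later. Distances below are measured in $\cN$.

In one more round we will find subtrees of $\cN$, called {\bf pieces}, which cover $W_0$, are at distance more than $\rho$ from one another, and number at most $k$ in each component of $\cN$. The choice of $\eta$ leaves room for this round and one further full round.

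For $(b)$, root the given tree at a vertex of degree $3$ and embed it by growing, starting outside $W_j$. The copy avoids $W_j$. The pieces are this copy and the single vertices of $W_0$.

For $(c)$, let the buds be $a,b$. Choose leaves $a'\in T_a$ and $b'\in T_b$ of depth at most $\log_2n$. Grow complete ternary trees directed away from $a'$ and $b'$, of depth $t$ with $\eta n\le3^t<3\eta n$. They lie in different components of $\cN$. Lemma~\ref{conn} joins them by a path $P_0$ in $G-W_j$ with at most $\ell$ vertices. Include $V(P_0)$ in $U'$ and finish the round.

Start with the following subtrees: the two directed paths from $a',b'$ to the ends of $P_0$, and the single vertices of $P_0$. While two subtrees are within distance $\rho$, unite them together with the path between them. There are at most $k$ such steps. Each involves a subtree containing neither directed path, so by induction all added vertices are within distance $k\rho$ of $P_0$. They are therefore at distance more than $\rho$ from $W_0$. By contracting the final subtrees, we find in their union with $P_0$ an $a'$--$b'$ path $Q$ that meets each subtree in a subpath of it or not at all. It has length $O(\log n)$. The pieces are these subpaths and the single vertices of $W_0\setminus\{a',b'\}$.

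In both cases, now perform a full round, so that all vertices of the pieces are grown. The {\bf branch} of an arc $e$ is the component of $\cN-e$ containing its head. Given an arc leaving a piece, form its {\bf shoot} by starting with this arc and taking, at each grown vertex reached, the two outgoing arcs whose branches contain the fewest pieces. The number of pieces in the branch at least halves at every step, so it is zero after $k$ steps.

Attach two shoots to each leaf of an old bud tree, except $a'$ and $b'$ in case $(c)$. In $(b)$, also attach two shoots to each leaf of the new tree. In $(c)$, attach one shoot to each vertex of $Q$; this is possible because one of its three outgoing arcs leaves its piece. Let $O^+$ be the piece $O$ together with its shoots. It contains at most $k+1$ edges of the path from $O$ to any other piece. Hence the trees $O^+$ are at distance more than $4$ from one another.

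In $(c)$, the joining path runs from $a$ to $a'$ in $T_a$, along $Q$, and from $b'$ to $b$ in $T_b$. The new bud at a vertex of $Q$ is the head of the first arc of its shoot. At any other vertex of the path it is the unused child.

It remains to check convexity. Take a path of $\cF\cup\cN$ of length at most $4$ with ends in the enlarged graph. If it avoids $W_0$, it lies in one tree $O^+$. Otherwise, each non-trivial segment before its first or after its last vertex of $W_0$ lies in one tree $O^+$. The part between these two vertices lies in $\cF$ and has its ends in $S$, so it lies in $S$.
\end{proof}

Operation $(c)$ gives no control of parity, so we recover it separately. An {\bf odd subdivision} replaces every edge by a path of odd length. A {\bf tail} is a pendant path ending in a bud.

\begin{lemma}\label{par}
Let $J$ be a connected bipartite graph with maximum degree at most $3$, diameter at most $20\log n$, and $m$ edges, where $1\le m\le n/\log^2n$. To a sound graph $H$ with at most $\gamma_1n/2$ vertices we can add, keeping soundness and all buds, a component with $O(m\log n)$ vertices of the following form. It is an odd subdivision of $J$ with a tail at every vertex, and with one more bud attached to every leaf of $J$.
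\end{lemma}
\begin{proof}
Let $K$ be a large constant. Add to $H$ as many components as possible, up to $m$, each of which is an odd cycle of length between $23$ and $K\log n$ with a bud attached to every vertex, subject to soundness.

Take a breadth-first spanning tree of $J$ and replace its edges by paths of length $11$. For every other edge $uv$ of $J$, attach pendant paths of length $11$ at $u$ and $v$. Attach a leaf to every vertex except the free ends of these paths, and a second leaf to every leaf of $J$. Add this tree by Lemma~\ref{ops}$(b)$. For each remaining edge $uv$, we must connect the two free ends so that the resulting $u$--$v$ path is odd.

If fewer than $m$ odd cycles were added, simply join the free ends by $(c)$. An even $u$--$v$ path would close an odd cycle with the tree. This cycle has length between $23$ and $K\log n$, and it has a bud at every vertex. Every other path between two of its vertices, internally disjoint from it, has length at least $11$. So by $(a)$ we could have added one more odd cycle, a contradiction.

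If $m$ odd cycles were added, use a different one for each edge $uv$. Choose vertices $c_1,c_2$ that divide it into arcs of length at least $11$, and join the two free ends to the buds at $c_1$ and $c_2$. Keep the arc that gives the right parity. Of the other arc keep only the vertex next to each $c_i$ and its bud, which form the tail at $c_i$. Finally, delete the unused cycles. These deletions are allowed by $(a)$.
\end{proof}

Let $\nu$ be the power of two with $n/\log^5n\le\nu<2n/\log^5n$.

\begin{lemma}\label{abs}
There are a Hamiltonian subgraph $H_0$ of $G-V(M)$, disjoint $\nu$-sets $A^*\subseteq A$ and $B^*\subseteq B$ of its vertices, called terminals, and sets $V(H_0)\subseteq Z\subseteq W$ satisfying (\ref{zw}), such that the following hold with $V_1=(V\setminus V(H_0))\cup A^*\cup B^*$.
\\$(a)$ Let $F\subseteq G+M$ be a linear forest on $V_1$ whose holes are exactly the terminals, with equally many isolated vertices in $A^*$ and $B^*$. Then $F$ extends to a Hamilton cycle of $G+M$.
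\\$(b)$ There is a linear forest $F_0$ on $V_1$ with $M\subseteq F_0\subseteq G+M$ and all edges inside $W$. In it the terminals are isolated, and all other vertices of $Z\cap V_1$ have degree two.
\\$(c)$ The terminals $p$ are the roots of disjoint trees $T_p\subseteq G[W\cap V_1]$. A root has one child. Any other vertex has two children if it is in $Z$, and none otherwise. Every edge of $F_0$ meeting $T_p$ belongs to $T_p$. A vertex joined in $F_0$ to exactly one child is joined to a child with the most descendants.
\end{lemma}
\begin{proof}
We use the Bene\v s network~\cite{Be}; see \cite[Section 3.2]{Le}. It is a connected acyclic digraph, formed by two butterflies, with $2\log_2\nu+1$ levels of $\nu$ vertices. Its in-degrees and out-degrees are at most $2$, and its undirected diameter is at most $4\log_2\nu$. Every bijection from the inputs to the outputs is realized by vertex-disjoint directed paths.

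Replace every vertex $v$ by an edge $v^-v^+$, and every arc $uv$ by an edge $u^+v^-$. In the resulting bipartite graph $J$, the terminals are the leaves $v^-$ for inputs $v$ and the leaves $v^+$ for outputs $v$. If we delete equally many terminals of the two kinds, a perfect matching remains: switch the edges $v^-v^+$ along disjoint paths linking them. Odd subdivisions inherit this property. Starting from the sound graph $M$, add an odd subdivision $D$ of $J$ by Lemma~\ref{par}. It has $O(n/\log^3n)$ vertices, say $d_1,\dots,d_{2h}$. The two kinds of terminals form $A^*$ and $B^*$; they lie in opposite classes if $G$ is bipartite.

Next add $h-1$ {\bf switches}, a gadget of the type used in~\cite{HMMP,DMMPS}. Lemma~\ref{par} with $J=C_4$ gives an even cycle with vertices $v_i$, $i\in\mathbb Z_{2k}$, and with tails. Join the tails of $v_i$ and $v_{-i}$ for $2\le i\le k-1$. Here and below we delete the buds that joining creates. Each of the two perfect matchings of the cycle now gives a cover of the switch by two paths. The first pairs the tail of $v_0$ with that of $v_1$, and the tail of $v_{-1}$ with that of $v_k$. The second pairs $v_0$ with $v_{-1}$, and $v_1$ with $v_k$.

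Put all switches in the first state. By further joins, form $h$ disjoint paths called wires. Wire $i$ runs from $d_{2i-1}$ through the second path of switch $i-1$ and the first path of switch $i$ to $d_{2i}$, omitting switches that do not exist. Let $H_0$ be the union of $D$, the switches and the wires. It has $O(n/\log n)$ vertices. The sound graph $H$ now consists of $M$, $H_0$, and one bud at each terminal.

To prove $(a)$, combine $F$, the wires, and a perfect matching of $D$ minus the non-isolated terminals of $F$. This is a $2$-factor in which every cycle contains a wire. Go through the switches in turn, and change the state of a switch if its two paths are on different cycles. This unites the two cycles. At the end all wires are on one cycle. The same argument without $F$ shows that $H_0$ is Hamiltonian.

Let $\cF$, $T_b$ and $S$ witness the soundness of $H$, with exactly $\cl(V(H))$ grown. Put $Z=\cl(V(H))\cup V(H_0)$ and $W=\widehat{V(H)}$. Then (\ref{zw}) follows from (\ref{clo}). For a terminal $p$ with bud $b$, let $T_p=T_b+pb$. To build $F_0$, start with $M$ and go down each $T_b$ from its root. Join every grown vertex to children until it has degree two, preferring the child with more descendants.

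The other grown vertices outside $H_0$ lie in $\cF-V(S)$. Call a vertex of this forest special if it has an $\cF$-neighbor in $S$. By convexity it has only one, and no two special vertices are within distance two. Root the components arbitrarily and go down each of them. Join every vertex to children, a special child first, until it has degree two or has no children left. A grown vertex has at least two children unless it is special and not a root. In that case it has a child, and it is joined to its parent, which has no other special child. So all these grown vertices get degree two. This proves $(b)$ and $(c)$.
\end{proof}

\section{Proofs of the combinatorial theorems}\label{sproof}

\begin{proof}[\bf Proof of Theorem~\ref{crit}]
Take the objects of Lemma~\ref{abs}, and let $F^*$ be the forest $F_0\cup\bigcup_pT_p$. A {\bf cover} is a graph $F$ on $V_1$ of maximum degree at most two, with $M\subseteq F\subseteq G+M$, such that
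\begin{itemize}
\item the holes of $F$ in $Z$ are exactly the terminals;
\item every edge of $F$ meeting $Z$ lies in $F^*$;
\item if a terminal $p$ is {\bf unused}, that is, isolated, then $F$ and $F_0$ contain the same edges of $T_p$.
\end{itemize}
Thus $F_0$ is a cover. The {\bf deficiency} of a cover is the sum of $2-d_F(v)$ over non-terminals $v$. Let $u_A,u_B$ be the numbers of used terminals in $A^*,B^*$. By Lemma~\ref{abs}$(a)$, we need an acyclic cover of deficiency zero with $u_A=u_B$. In the bipartite case $H_0$ is balanced, so (\ref{bal}) gives
\begin{equation}\label{bal2}
(\text{deficiency in }A)-(\text{deficiency in }B)=u_A-u_B.
\end{equation}

Apart from the descents defined in Step 2, every pivot will lie outside $W$. By the second condition, such a rotation ends outside $Z$, and it deletes no edge of $F^*$. Consequently, all merges below turn covers into covers. No edge of $M$ is deleted by a rotation, so in the bipartite case a sequence ends in the class where it starts.

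Let $L_0=\lceil n^{0.1}\rceil$. Given a cover $F$, obtain $F'$ by temporarily deleting edges, so that each component with more than $2n^{0.3}$ vertices falls into paths with between $n^{0.3}/2$ and $2n^{0.3}$ vertices. At each endpoint of a deleted edge, the first $L_0$ vertices of its path form a {\bf buffer}. The buffers contain $O(n^{0.8})$ vertices. When we work in $F'$, no start or pivot will lie in a buffer. The buffers then stay intact and the deleted edges can be restored afterwards. Any cycle created in this way has at least $L_0$ vertices.

\medskip\noindent{\bf Step 1. Reducing the deficiency.}
Among covers with no used terminal and no cycle shorter than $L_0$, choose $F$ of minimum deficiency. We claim that its deficiency is at most $20n^{0.91}$. Otherwise, by (\ref{bal2}) in the bipartite case, each of $A$ and $B$ contains at least $5n^{0.91}$ non-terminal holes of $F$.

Work in $F'$ with all cells free, and let $P$ be $V\setminus W$ minus the buffers. Form one system from all sequences that start at these holes in $A$ and have pivots in $P$, with seeds of length zero. Form another for $B$. If the end of a member is adjacent to an unaltered hole $z\in P$, then $z$ is on the active path, since otherwise adding that edge would lower the deficiency. Hence (R) holds.

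A cell contains at most two holes. So with probability $1-o(1)$, a random $\cA$ is typical for the first system, its complement is typical for the second, and both have $|R_0|\ge n^{0.91}$. Lemma~\ref{grow} gives poor sets of ends in both systems. They lie in disjoint cells, so by $(ii)$ we can merge two sequences. This lowers the deficiency, a contradiction.

\medskip\noindent{\bf Step 2. Making long cells hard to reach from the terminals.}
Put
\[
\tau=\lceil(\log\log n)^2\rceil,\qquad\theta=2^{-\tau^5},\qquad s_0=2^{-2\tau}n,\qquad L=n^{0.02}.
\]
Consider a cover $F$ with deficiency at most $20n^{0.91}$, no cycle shorter than $L_0$, and $u_A=u_B\le\lceil n^{0.99}\rceil$. A cell of $F'$ is {\bf long} if it has more than $L$ vertices, and {\bf short} otherwise. Let $\Phi$ consist of the non-terminal holes of $F'$, the buffers, and the inner vertices $z$ of path cells $Q$ for which a component of $Q-z$ has fewer than $\theta|Q|$ vertices. Then $|\Phi|\le3\theta n$. Let $P=V\setminus(W\cup\Phi)$.

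A sequence in $F'$ is {\bf careful} if its pivots avoid $\Phi$ and it obeys one rule. When the pivot is in a cell touched earlier but is not on the active path, the new active path is the longer of the two possible ones.

At least $\nu/2$ terminals $p$ in each of $A^*,B^*$ are unused and satisfy $|T_p|\le10n/\nu$ and $V(T_p)\cap\Phi=\emptyset$. For each of them we fix a careful sequence, its {\bf descent}. Start at $p$. While the current end is in $Z$, use as the pivot its child to which it is not joined. A pivot in $Z$ is joined to both its children, so the next end is one of them. A pivot outside $Z$ is a leaf of $T_p$ whose two edges in $F$ are not in $F^*$, so the next end is outside $Z$.

By Lemma~\ref{abs}$(c)$, the subtree below the pivot at least halves each time. Hence a descent has fewer than $\tau$ rotations. It alters no vertex outside $W$ except possibly its last end, and it changes no edge of $F^*$ outside $T_p$. The last end is an $F'$-neighbor of a vertex of $T_p$, so at most two descents share it. A {\bf regular} sequence is a careful sequence consisting of a descent followed by rotations with pivots in $P$.

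Take any $\nu/4$ or more descents as seeds. Each is available with probability at least $2^{-\tau}$. A cell $Q$ is touched by at most $|Q|$ descents, so the number of available ones has variance at most $\sum|Q|^2\le2n^{1.3}$. By Chebyshev's inequality, with probability $1-O(n^{-0.1})$,
\begin{equation}\label{src}
|R_0|\ge 2^{-\tau-4}\nu.
\end{equation}
For these seeds $E=\emptyset$. Both $s_0$ and $|\Phi|$ are $o(2^{-\tau}\nu)$.

Let $\Lambda$ be the set of last ends of regular sequences that have at most $2\tau^2$ rotations and touch a long cell. Call $F'$ {\bf clean} if $|\Lambda|<s_0$.

\medskip\noindent{\it Claim 1. If $F'$ is not clean, then we can merge two regular sequences, one from $A^*$ and one from $B^*$, each with at most $\tau^5$ rotations, one of which touches a long cell.}

\smallskip
By symmetry, assume that sequences from $A^*$ account for at least $s_0/2$ vertices of $\Lambda$. We choose such sequences $\sigma_1,\dots,\sigma_k$ and disjoint sets $Y_1,\dots,Y_k$ of size $\tau^3$, with $k\tau^3\ge\eps s_0/100$. Every vertex of $Y_i$ will be the end of a regular continuation of $\sigma_i$ by at most $\tau$ rotations.

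Suppose that the union $Y$ of the sets chosen so far has size less than $\eps s_0/100$. Let $\Phi'$ consist of $\Phi$ and all $F'$-neighbors of vertices of $Y$. Let $Z'\subseteq V\setminus Z$ be a largest set of size at most $\eps n/2$ with $|N[Z']\setminus(W\cup\Phi')|\le(3+\eps/4)|Z'|$. By (\ref{zw}), $|Z'|\le4|\Phi'|/\eps\le s_0/10$. Put $P'=V\setminus(W\cup\Phi'\cup N[Z'])$. By maximality, every $X\subseteq V\setminus(Z\cup Z')$ with $|X|\le\eps n/4$ has $|N(X)\cap P'|\ge(2+\eps/4)|X|$.

Choose the next sequence $\sigma$ to end outside $Z'$. In the graph obtained by performing $\sigma$, form a system with no free cells and one seed, of length zero, at the end of $\sigma$. Its members are the regular continuations of $\sigma$ in which each pivot lies in $P'$ and has not been altered since $\sigma$. They end outside $Z\cup Z'$. By Lemma~\ref{rot}, $|R_{t+1}|\ge(1+\eps/8)|R_t|$ as long as $|R_t|\le\eps n/4$. Thus $|R_\tau|\ge2\tau^3$. At most $5\tau^2$ of these ends are altered by $\sigma$. The others have an $F'$-neighbor in $P'$, and so lie outside $Y$. This supplies the next set $Y_i$.

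Now take the $\sigma_i$ as seeds in $F'$, with all regular continuations as members and all cells free. Let the support of $\sigma_i$ consist of the cells touched by it and by one continuation to each vertex of $Y_i$. There are at most $2\tau^4$ of them. Put $\pi=2^{-2\tau^4}$, and let $k'$ be the number of available seeds. Since $\mathbb Ek'\ge\pi k$, we have $k'\ge\pi k/2$ with probability at least $\pi/2=n^{-o(1)}$.

Hence there is a typical $\cA$ with $k'\ge\pi k/2$ whose complement is typical and satisfies (\ref{src}) for the system of regular sequences from $B^*$, seeded by their descents. In the first system,
\[
|R_\tau|\ge k'\tau^3\ge2^{-3\tau^4}n,\qquad |E|\le5\tau^2k',\qquad|\Phi|=o(k'\tau^3).
\]
So Lemma~\ref{grow} gives a poor set at depth $O(\tau^4)$. In the second system it gives one at depth $O(\tau)$. Condition $(ii)$ now proves Claim 1.

\medskip
Write $\overline u=\min\{u,L_0\}$, and let $\Psi(F)$ be the sum of $\log\overline{|Q|}$ over the path components $Q$ of $F$.

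\medskip\noindent{\it Claim 2. The merge in Claim 1 increases $\Psi(F)$ by at least $0.019\log n$.}

\smallskip
Restoring a deleted edge lowers $\Psi$ by exactly $\log L_0$, both before and after the merge. So we may work in $F'$. Follow one of the two sequences. Let $a$ be the order of its active path, and let $m\ge a$ be the total order of the cells touched so far. Initially $a=m=1$.

A pivot on the active path leaves $e^\Psi$ unchanged. Any other pivot in a touched cell multiplies it by at least $1/3$, because the sequence is careful. Suppose that the pivot lies in an untouched path of order $q$. Its removal leaves parts of orders $q_1,q_2\ge\theta q$, and $e^\Psi$ is multiplied by
\[
\frac{\overline{a+q_1+1}\cdot\overline{q_2}}{\overline a\cdot\overline q}\ \ge\ \theta^2\,\frac{\overline{a+q}}{\overline a}\ \ge\ \theta^2\,\frac{\overline{m+q}}{\overline m}.
\]
For an untouched cycle of order $q$ the factor is $\overline{a+q}/\overline a$, which satisfies the same bound. Thus the whole sequence multiplies $e^\Psi$ by at least $\theta^{2\tau^5}\overline m$, where $m$ now has its final value. Let $m'$ be the final value for the other sequence. The last edge of the merge divides $e^\Psi$ by at most $\min\{\overline m,\overline{m'}\}$. The total factor is therefore at least $\theta^{4\tau^5}L=n^{0.02-o(1)}$, proving Claim 2.

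\medskip
Start with the cover from Step 1, and apply Claim 1 as long as the cut graph is not clean. The deficiency does not change. Suppose that $k=\lceil n^{0.99}\rceil$ merges are made. Then $\Psi\ge0.019k\log n$. But the cover has at most $1.1k$ non-trivial paths, so concavity gives $\Psi\le1.1k\log(n/k)\le0.011k\log n$. This is a contradiction. We therefore reach a cover $F_2$ with $F_2'$ clean. From now on, short cells, descents, regular sequences, $\Phi$ and $\Lambda$ refer to $F_2'$.

\medskip\noindent{\bf Step 3. Removing all cycles and holes.}
The short cells are path components of $F_2$. There are at most $n^{0.9}$ cycles in $F_2$. From each, delete an edge that is not in $F^*$. This gives an acyclic cover of deficiency at most $21n^{0.91}$. We now lower the deficiency repeatedly, each time creating no cycle and touching $O(\log^2n)$ components. No edges are temporarily deleted in this step. Let $F$ be the current cover. The short cells touched so far contain at most $n^{0.94}$ vertices.

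Let $x$ be a non-terminal hole, and consider all sequences in $F$ from $x$ with pivots in $V\setminus W$. Suppose that one of them, with at most $\log^2n$ rotations, ends next to an unaltered hole that is outside $W$ and off the active path. Then we add that edge and are done. Otherwise these sequences satisfy (R), with a seed of length zero and with $V\setminus W$ as the set of pivots.

By Lemma~\ref{rot} with no free cells and (\ref{zw}), we can choose $\lceil n^{0.91}\rceil$ of these sequences with distinct ends and $O(\log n)$ rotations each. Declare free the short cells that have been touched neither by these sequences nor earlier in this step. Reserve all other components of $F$. The short cells that are not free contain at most $n^{0.95}$ vertices. The chosen sequences are always available. So for every typical $\cA$, Lemma~\ref{grow} gives a poor set of ends at depth $O(\log n)$.

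Choose a class of terminals. In the bipartite case take the one opposite to $x$, and otherwise take one with the fewest used terminals. At least $\nu/2-2s_0-n^{0.95}\ge\nu/4$ of its descents touch only free cells. Take them as seeds of a second system. Its members are their regular continuations with pivots in $P''$, the set of vertices of free cells outside $W\cup\Phi$. These are sequences in $F$ as well as in $F_2'$.

Let $t\le\tau^2$ and $z\in N[R_t]\setminus(P''\cup W\cup\Phi)$. If $z$ lies in a long cell, then one more rotation in $F_2'$ shows that $z$ has an $F_2'$-neighbor in $\Lambda$. Otherwise $z$ lies in a short cell that is not free. Therefore
\[
|N[R_t]\setminus(P''\cup W)|\le|\Phi|+2s_0+n^{0.95}=o(2^{-\tau}\nu).
\]
By (\ref{src}) and Lemmas~\ref{rot} and~\ref{grow}, with probability $1-o(1)$ the complement of $\cA$ gives a poor set of ends in the second system, at depth $O(\tau)$. By $(ii)$, we can merge a sequence from $x$ with a sequence from an unused terminal. This lowers the deficiency.

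We end with an acyclic cover of deficiency zero. In the bipartite case $u_A=u_B$ by (\ref{bal2}). In the other case $|u_A-u_B|\le1$ by our choices, and $u_A+u_B$ is even, so again $u_A=u_B$. Lemma~\ref{abs}$(a)$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{expa}]
Apply Theorem~\ref{crit} with $M=\emptyset$, $A=B=V(G)$ and $0<\eps<\min\{C-2,\,1/(5C)\}$. Condition $(i)$ holds under either hypothesis. In a $C$-expander every $\eps$-poor set has at least $n/(2C)$ vertices, so $(ii)$ holds. Under the second hypothesis every $\eps$-poor set $X$ has more than $n/4$ vertices, and $|N[X]|\ge(C+1)\lfloor n/4\rfloor>3n/4$. Again $(ii)$ holds.
\end{proof}

\section{Hamilton cycles from Laplacian eigenvalues}\label{sspec}
As in~\cite{BrHa,GuLi,MTWZ}, eigenvalues enter only through the separation inequality.

\begin{theorem}[Haemers~\cite{Ha}]\label{sep}
If no edge joins the disjoint sets $X,Y\subseteq V(G)$, then
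\[
|X||Y|\le\Big(\frac{\mu_n-\mu_2}{\mu_n+\mu_2}\Big)^2(n-|X|)(n-|Y|).
\]
\end{theorem}

To reach the exact constant, we must also treat graphs with an independent set of size nearly $n/2$. The next lemma will cover their exceptional vertices.

\begin{lemma}\label{tok}
Let $Z$ be a set of vertices of a graph such that $|N[X]|\ge5|X|$ for all $X\subseteq Z$. There is a set $U\subseteq N[Z]$ of size $5|Z|$ with the following property. For every $Z_0\subseteq Z$ and every set $M$ of disjoint pairs of vertices, we can add to $M$ edges of the graph from $Z_0$ to $U$ and obtain a linear forest in which all vertices of $Z_0$ have degree two. Every other vertex receives at most one added edge.
\end{lemma}
\begin{proof}
By Hall's theorem, there are disjoint $5$-sets $U_z\subseteq N[\{z\}]$ for $z\in Z$. Let $U$ be their union, and draw arcs from $z$ to $U_z$. All in-degrees are at most one, so the directed cycles, including loops, are disjoint. Delete one arc from each. Every $z$ keeps at least four children.

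Process $Z_0$ with parents before children. When $z$ is reached, it has degree at most two and its children have received no added edge. Join it to children until it has degree two. Each time at most one child would close a cycle, and we avoid that child.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{spec}]
Since $2\mu_2\ge\mu_n$, disjoint sets of sizes $xn$ and $yn$ with no edge between them satisfy
\begin{equation}\label{nine}
9xy\le(1-x)(1-y).
\end{equation}
Applying this to $X$ and $V(G)\setminus N[X]$, we find that every set of size $xn$ has
\begin{equation}\label{fx}
|N(X)|\ge\frac{8x(1-x)}{1+8x}\,n=\Big(\frac12-\frac{(4x-1)^2}{2(1+8x)}\Big)n.
\end{equation}
We use three consequences of (\ref{fx}).
\begin{itemize}
\item[(S1)] If $|X|\le n/100$, then $|N(X)|\ge7|X|$.
\item[(S2)] If $|X|=\lceil n/4\rceil$, then $|N(X)|\ge n/2-O(1/n)$, and so $|N(X)|\ge n/2$ by integrality.
\item[(S3)] If $X\ne\emptyset$ and $|N(X)|\le(2+\eps)|X|$, then $|X|\ge(1/4-\eps/8)n$.
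\end{itemize}

Let $\gamma>0$ be a sufficiently small absolute constant, and let $\eps$ be small in terms of $\gamma$. In this proof implied constants are absolute. By (S1) and Theorem~\ref{crit}, we may assume that there are disjoint $\eps$-poor sets $X,Y$ with no edge between them. By (S3) and (\ref{nine}), both have size $(1/4+O(\eps))n$. If $I_X$ is the independent set showing that $X$ is poor, then (\ref{fx}) gives
\[
|X\setminus I_X|\le(2+\eps)|X|-|N(X)|=O(\eps n),
\]
and likewise for $Y$. So $G$ has an independent set $A_0$ with $(1/2-\gamma)n\le|A_0|\le n/2$. We now reduce to the bipartite case of Theorem~\ref{crit}.

Let $B_0=V(G)\setminus A_0$, and let $G_0$ be the bipartite subgraph between $A_0$ and $B_0$. If $X\subseteq B_0$ and $|X|>\gamma n$, then by (S2) fewer than $\lceil n/4\rceil$ vertices of $A_0$ have no neighbor in $X$. With (S1), this shows that
\[
|N_{G_0}[X]|\ge7|X|-7\gamma n\qquad\text{whenever }|X|\le n/100.
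\]
Put $\beta=\sqrt\gamma$ and take a maximal matching in $G[B_0]$. In {\bf Case 1} it has at least $\beta n$ edges, and we put $C_0=\emptyset$. In {\bf Case 2} it has fewer, and $C_0$ is its vertex set.

Let $Z'$ be a largest set of size at most $n/100$ with $|N_{G_0}[Z']\setminus C_0|\le6|Z'|$. Then $|Z'|\le7\gamma n+|C_0|$. So $Z=C_0\cup Z'$ has size at most $7\gamma n$ in Case 1, and at most $5\beta n$ in Case 2. Let $G_1=G_0-Z$, with classes $A_1$ and $B_1$. By the maximality of $Z'$,
\begin{equation}\label{six}
|N_{G_1}[X]|\ge6|X|\qquad\text{whenever }X\subseteq V(G_1)\text{ and }|X|\le n/200.
\end{equation}

\medskip\noindent{\it Claim. There are $O(\beta n)$ disjoint non-trivial paths in $G$ whose inner vertices are exactly the vertices of $Z$, such that the number $b$ of ends in $A_1$ minus the number of ends in $B_1$ equals $2(|A_1|-|B_1|)$.}

\smallskip
By (S1), Lemma~\ref{tok} applies to $Z$ in $G$ and gives a set $U$. Greedily assign disjoint pairs of neighbors in $A_1\setminus U$ to vertices of $Z$, for as long as possible. Let $Z_A$ be the set of vertices that receive a pair. Define $Z_B$ in the same way using $B_1\setminus U$.

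The set $Z\setminus Z_A$ has at most $7|Z|$ neighbors in $A_1$. Choose $\lceil n/4\rceil$ other vertices of $A_1$. All their neighbors lie in $B_1\cup Z_A$, so (S2) gives $|B_1|+|Z_A|\ge n/2$. Equivalently,
\begin{equation}\label{hub}
|Z_A|-|Z\setminus Z_A|\ge|A_1|-|B_1|.
\end{equation}

Apply Lemma~\ref{tok} with $M=\emptyset$ and $Z_0=Z\setminus(Z_A\cup Z_B)$. Then bring every vertex of $Z_A\cup Z_B$ to degree two by edges to its assigned pairs. Every way of doing this gives paths whose set of inner vertices is $Z$, with $b$ even. First let all vertices of $Z_A$ use their pairs in $A_1$. If $e$ edges of the paths join $Z_A$ to $Z\setminus Z_A$, then by (\ref{hub}),
\[
b\ge(2|Z_A|-e)-(2|Z\setminus Z_A|-e)\ge2(|A_1|-|B_1|).
\]

In Case 1 the excess is an even number of size $O(\gamma n)$. We remove it by adding, as new paths, edges of the large matching that avoid the present paths. In Case 2 the set $B_1$ is independent. By the symmetric argument, $b\le2(|A_1|-|B_1|)$ when all vertices of $Z_B$ use their pairs in $B_1$. We pass between the two choices by changing one edge at a vertex of $Z_A\cap Z_B$ at a time. Each change lowers $b$ by two, so equality occurs on the way. This proves the claim.

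\medskip
Let $M_1$ be the set of pairs of ends of these paths. Then $G_1$ and $M_1$ satisfy (\ref{bal}). Let $Z''\subseteq V(G_1)$ be a largest set of size at most $n/200$ with $|N_{G_1}[Z'']\setminus V(M_1)|\le5|Z''|$. By (\ref{six}), $|Z''|\le2|M_1|$. By Lemma~\ref{tok} in $G_1$, extend $M_1$ to a linear forest inside $V(M_1)\cup N_{G_1}[Z'']$ in which all vertices of $Z''$ have degree two.

Delete from $G_1$ the vertices of degree two in this forest. Call the result $G_2$, with classes $A\subseteq A_1$ and $B\subseteq B_1$. Let $M$ consist of the pairs of ends of the non-trivial paths of the forest. Since only edges of $G_1$ were added, (\ref{bal}) still holds. Both $|M|$ and $n-|V(G_2)|$ are $O(\beta n)$. By the maximality of $Z''$,
\[
|N_{G_2}[X]\setminus V(M)|\ge5|X|\qquad\text{whenever }X\subseteq V(G_2)\text{ and }|X|\le n/400.
\]
So condition $(i)$ of Theorem~\ref{crit} holds in $G_2$ with $\eps'=1/400$, and every $\eps'$-poor set of $G_2$ has more than $n/400$ vertices.

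Let $X\subseteq A$ be $\eps'$-poor in $G_2$. For small $\gamma$ we have $|N_G(X)|\le(2+2\eps')|X|$, so $|X|\ge(1-\eps')n/4$ by (S3). Apply (\ref{fx}) to a subset of $X$ of size $\lceil(1-\eps')n/4\rceil$. It shows that at most $(\gamma+\eps'^2)n<n/400$ vertices of $B_0$ have no neighbor in $X$. Hence $X$ has an edge to every $\eps'$-poor subset of $B$, which is condition $(ii)$.

By Theorem~\ref{crit}, $G_2+M$ has a Hamilton cycle containing $M$. Replacing the edges of $M$, and then those of $M_1$, by their paths gives a Hamilton cycle of $G$.
\end{proof}

\end{document}
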